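\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\bd}{{\bf d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{POINCAR\'E'S DENSITY CONJECTURE FOR THE CUBIC KLEIN--GORDON
EQUATION ON THE TWO-TORUS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the periodic orbits of the equation
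$u_{tt}-\Delta u+mu+u^3=0$ on $\T^2$ are dense in the space of its
continuous solutions, a class in which the Cauchy problem is globally
well posed. That is, every solution, of any size, is approximated
uniformly on any bounded time interval by periodic solutions of large
period. These have absolutely convergent Fourier series, and one of
them can approximate any finite number of prescribed solutions in
turn. The result holds for every $m>0$. The equation is not perturbed
and the nonlinearity is not smoothing: the force that closes the orbit
is produced by small waves of high frequency which are part of the
solution.
\end{abstract}

\section{Introduction}

In 1892 Poincar\'e [Poi92, \S36] conjectured that, given any solution
of a Hamiltonian system, one can find a periodic solution, possibly of
very long period, which stays as close to it as one wishes for as long
as one wishes. The theorem of Birkhoff and Lewis [BL34] was a step in
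this direction, and it led to the proof that KAM tori lie in the
closure of the periodic orbits [CZ83, BBV04]. Density is known for
generic systems in several classes, through closing lemmas which
modify the equation [PR83, Iri15, AI16]. Here we prove Poincar\'e's
statement, in the uniform norm, for a given PDE, namely
\begin{equation}\label{KG}
u_{tt}-\Delta u+mu+u^3=0,\qquad x\in\T^2=(\R/2\pi\Z)^2,\quad m>0 .
\end{equation}

The study of Birkhoff--Lewis orbits in infinite dimension was started
by Bambusi and Berti [BB05]. For equations with a smoothing
nonlinearity they found periodic orbits of long period accumulating at
the origin. Biasco and Di Gregorio [BD10] then treated the one
dimensional wave equation. These orbits are continuations of resonant
tori of a normal form, so they are small and close to finitely many
linear modes.

Near an arbitrary solution there are two new difficulties. First,
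there is no normal form and no recurrence theorem, so it is not clear
that even an approximate periodic orbit exists. Second, nothing is
known about the linearized equation along such an orbit, so no
implicit function theorem is available to correct it.

We overcome the first difficulty by a very weak damping of finitely
many modes. It makes the amplitude of the solution small, after which
the nonlinearity is essentially nonresonant and the solution can be
switched off. Doing this in both time directions we obtain an
approximate periodic orbit. Its error is small in the Wiener algebra,
although the period is very long.

For the second difficulty we use the infinitely many degrees of
freedom as controls. Each Fourier component of the error is cancelled
by the product of three waves of high frequency which satisfy the
nonlinear dispersion relation. This is done in two stages. In the
first one all the triples share one wave and the signs of the others
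are random, so that the correction is uniformly small in spite of the
large number of components. The second stage is an iteration which
removes the remaining error, one component at a time, by moving the
period slightly.

Periodic solutions of nonlinear wave equations have been obtained by
variational methods [Rab78], by Nash--Moser schemes near an
equilibrium [CW93, Bou95, BeBo10] and by computer assisted proofs
[FM26]. We do not know of an earlier density theorem for a given
nonintegrable Hamiltonian PDE. On the other hand our solutions are less
regular than those of [BB05, BD10], see remark \ref{limits}.

Cancelling an error by fast oscillations is the idea of Nash [Nas54].
It was used for the Euler equations in [Shn97, DS13], and for
dispersive equations by Christ [Chr05] and in [GMPR26, Pen26]. Those
works produce solutions too rough for uniqueness to hold, while ours
are orbits of a well defined flow. The reserve of mass used below
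plays the role of the prescribed energy of [DS13]. That a control
acting for a long time can be cheap is known in the linear theory as
null controllability with vanishing energy [PZ03], and the use of
random signs goes back to Salem and Zygmund [SZ54].

\section{Main result}

Let $\cS$ be the set of the real continuous functions on $\R\times\T^2$
which solve \eqref{KG} in the sense of distributions, with the topology
of uniform convergence on compact sets. It is a complete separable
metrizable space, on which the time translations
$\Phi^su=u(\cdot+s,\cdot)$ define a continuous flow. Let $\cS_0$ be the
corresponding space for the linear equation $z_{tt}-\Delta z+mz=0$.
The elements of both spaces are in $C^2(\R;H^{-2})$, so they have
Cauchy data. The Cauchy problem is well posed in the following sense.

\begin{proposition}\label{wp}
For every $z\in\cS_0$ there is a unique $u\in\cS$ with the same Cauchy
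data at $t=0$. The map $z\mapsto u$ is a homeomorphism of $\cS_0$ onto
$\cS$. The smooth solutions are dense in $\cS$.
\end{proposition}

The proof is given in the Appendix.

\begin{theorem}\label{main}
Let $m>0$. For any $U_1,\dots,U_\ell\in\cS$ and any $R,\varepsilon>0$
there exist a time periodic solution $u\in\cS$, with absolutely
convergent Fourier series in $(t,x)$, and times $t_1,\dots,t_\ell$ such
that
\begin{equation}\label{close}
|u(t+t_i,x)-U_i(t,x)|<\varepsilon\qquad
\text{for } |t|\le R,\ x\in\T^2,\ i=1,\dots,\ell .
\end{equation}
\end{theorem}

\begin{corollary}\label{poincare}
Every $U\in\cS$ is the limit in $\cS$ of a sequence of periodic
solutions whose minimal periods tend to infinity.
\end{corollary}

\proof Apply the theorem to $U$, to $0$ and to a fixed nonzero
solution, with $R$ large and $\varepsilon$ small, and translate time by
$t_1$. We have $|u|<\varepsilon$ on a time interval of length $2R$ but
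not everywhere, so the minimal period exceeds $2R$. \qed

\begin{remark}\label{limits}
The spatial Fourier coefficients of our periodic solutions are $C^2$
functions of time and solve Hamilton's equations in the classical
sense. We do not claim that these solutions have finite energy, and we
leave open whether the smooth periodic solutions are dense. In the
energy norm the analogue of theorem \ref{main} with $\ell\ge2$ is
false, because the energy is conserved.
\end{remark}

\begin{remark}
The space dimension is used in an essential way in lemma \ref{off}: on
$\T^2$ the embedding of $H^1$ in the Wiener algebra fails only by a
logarithm.
\end{remark}

\section{Proof of theorem \ref{main}}

By proposition \ref{wp} we may assume that the $U_i$ are smooth. Let
$\kappa\in(0,1]$ be a small number, to be fixed at the end. We first
consider the equation with a larger mass,
\[
F(u):=u_{tt}+\Lambda^2u+u^3=0,\qquad \Lambda:=(m+\kappa-\Delta)^{1/2}.
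\]
The excess $\kappa$ will be supplied later by the waves that we add.
Let $U_i^\kappa$ be the solution of this equation with the Cauchy data
of $U_i$. As $\kappa\to0$ one has $U_i^\kappa\to U_i$ uniformly for
$|t|\le R$. The energies
$\frac12\|u_t\|_2^2+\frac12\|\Lambda u\|_2^2+\frac14\int u^4$ of the
$U_i^\kappa$ are bounded by a constant $E$ independent of $\kappa$. The
measure on $\T^2$ is normalized, and
$\lambda_k:=(m+\kappa+|k|^2)^{1/2}$.

If $f=\sum_ke^{\ii k\cdot x}\int e^{\ii\tau t}d\nu_k(\tau)$, we denote
by $\|f\|_\cA$ the sum of the total variations of the measures $\nu_k$.
This is an algebra norm and it dominates the sup norm. For a periodic
function it is the sum of the moduli of the Fourier coefficients. For a
function of $t$ alone it is invariant under translations and dilations,
and $\|f\|_\cA\le C\|f\|_{H^1(\R)}$.

For $\omega>0$ and $\xi=(\tau,k)\in\R\times\Z^2$ put
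\[
\Gamma_\omega:=\{(\omega l,k):\ l\text{ odd},\ k\in\Z^2\},\qquad
e_\xi:=2\cos(\tau t+k\cdot x).
\]
Let $\cP_\omega$ be the space of the finite real linear combinations of
the $e_\xi$, $\xi\in\Gamma_\omega$. We write
$u=\sum_{\tau>0}u_\xi e_\xi$ and $u_{-\xi}=u_\xi$, and we denote by
$\av{\cdot}$ the space-time mean. A product of three elements of
$\cP_\omega$ is in $\cP_\omega$, and $\cP_\omega\subset\cP_{\omega/n}$
for odd $n$. We say that $u\in\cP_{1/q}$ has {\it complexity} $N$ if
$q\le N$ is an integer and the frequencies of $u$ satisfy $|\xi|\le N$.
Such a function has $O(N^4)$ terms.

\subsection{The approximate orbit}

\begin{lemma}\label{off}
Let $U$ be a smooth solution of $F(U)=0$ with energy at most $E$. There
is $C$ such that, for every large $J$, one can find a smooth function
$u$ on $\R\times\T^2$, equal to $U$ for $|t|\le R$ and to $0$ for
$|t|\ge J^C$, with
\[
\|F(u)\|_\cA\le J^{-1/40},\qquad
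\sup_t\|u(t)\|_2\le1+\sqrt{2E/m}.
\]
Each derivative of $u$ is bounded by a power of $J$.
\end{lemma}

\proof The two time directions are treated in the same way. So we shift
time and modify $U$ only for $t\ge0$. The constants implied by
$\lesssim$ do not depend on $J$. Fix a smooth nondecreasing function
$\alpha$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Let $\Pi$ be
the projector on the modes $|k|\le J$, and let $\gamma=J^{-7}$.

\smallskip
{\it Step 1: damping.} Let $v$ be equal to $U$ for $t\le0$ and solve
\begin{equation}\label{damped}
v_{tt}+\Lambda^2v+g=0,\qquad g:=\beta(t)\big(v^3+\gamma\alpha(t)\Pi v_t\big).
\end{equation}
To begin with take $\beta\equiv1$. Then the energy decreases and
$\gamma\int\alpha\|\Pi v_t\|_2^2\,dt\le E$. Hence the mean of
$\|\Pi v_t\|_2^2$ over $[1,1+J^8]$ is at most $E/J$. On this interval
\[
\frac{d}{dt}(v_t,\Pi v)=\|\Pi v_t\|_2^2-\|\Lambda\Pi v\|_2^2
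-(v^3,\Pi v)-\gamma(\Pi v_t,\Pi v),
\]
and $(v^3,\Pi v)\ge-\|v^3\|_2\|(1-\Pi)v\|_2\ge-C/J$. So the mean of
$\|\Lambda\Pi v\|_2^2$ is also $O(1/J)$. Using the energy bound for the
modes $|k|>J$, we find a time $t_*\in[1,1+J^8]$ at which
\begin{equation}\label{small}
\|v\|_2+\|v_t\|_{H^{-1}}\lesssim J^{-1/2}.
\end{equation}

From now on take $\beta(t)=1-\alpha(t-t_*)$. This does not change $v$
for $t\le t_*$. The energy, with the quartic term multiplied by
$\beta$, still decreases. For $t\ge t_*+1$ the function $v$ coincides
with a free wave
\[
z=\sum_{k\in\Z^2,\ \sigma=\pm1}z_{k,\sigma}
e^{\ii(\sigma\lambda_kt+k\cdot x)} .
\]
Since $\|v^3\|_{H^{-1}}\lesssim\|v^3\|_{4/3}\le\|v\|_2\|v\|_8^2$,
Gronwall's lemma extends \eqref{small} to $I=[t_*-1,t_*+1]$. The
embedding $W^{1,4/3}\subset H^{1/2}$ gives
\begin{equation}\label{cube}
\|v^3\|_{H^{1/2}}\lesssim\|v\|_{H^1}\|v\|_8^2
\lesssim\|v\|_{H^1}^{5/2}\|v\|_2^{1/2}.
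\end{equation}
In particular $\|g\|_{H^{1/2}}\lesssim J^{-1/4}$ on $I$.

The damping does not increase any Sobolev norm, so by \eqref{cube} the
norm of $(v,v_t)$ in $H^{3/2}\times H^{1/2}$ grows at most linearly. By
induction, using
$\|v^3\|_{H^s}\lesssim\|v\|_\infty^2\|v\|_{H^s}$, all the Sobolev norms
are bounded by powers of $J$. The same follows for the time
derivatives from \eqref{damped}. Finally the damping term
$f:=\gamma\alpha\beta\Pi v_t$ is supported in $[0,t_*+1]$, and
$\|\Pi v_{tt}\|_2\lesssim J$. Thus
\[
\|f\|_\cA\lesssim\sum_{|k|\le J}\|f_k\|_{H^1(\R)}
\lesssim J\cdot\gamma\cdot J^4\cdot J=J^{-1}.
\]

\smallskip
{\it Step 2: comparison with the free wave.} Put
$\psi(t)=\alpha(t-t_*+1)$ and $y=\psi\cdot(v-z)$, which is supported in
$I$. By Duhamel's formula the $k$-th Fourier coefficient of $y$ is a
sum of two terms of the form
$\lambda_k^{-1}e^{\pm\ii\lambda_kt}\phi(t)$, with
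$\|\phi\|_{H^1(\R)}\lesssim\|g_k\|_{L^2(I)}$. Since
$\sum\lambda_k^{-3}<\infty$,
\[
\|y\|_\cA\lesssim\|g\|_{L^2(I;H^{1/2})}\lesssim J^{-1/4}.
\]
The coefficients of $z$ satisfy
\[
\sum\lambda_k^2|z_{k,\sigma}|^2\lesssim1,\qquad
\sum|z_{k,\sigma}|^2\lesssim J^{-1},\qquad
\sum_{|k|>J_1}|z_{k,\sigma}|\le J^{-1},
\]
where $J_1$ is a suitable power of $J$. Hence
$\|z\|_\cA\lesssim(\log J)^{1/2}$.

\smallskip
{\it Step 3: the nonlinearity is almost nonresonant.} The function
$z^3$ is the sum of the terms $z_1z_2z_3e^{\ii(\tau t+k\cdot x)}$, where
$z_j=z_{k_j,\sigma_j}$, $\tau=\sum\sigma_j\lambda_{k_j}$ and
$k=\sum k_j$. Let $Z_1$ be the sum of those with
$\big||\tau|-\lambda_k\big|\le J^{1/8}$, and let $Z_2=z^3-Z_1$. We claim
that
\begin{equation}\label{near}
\|Z_1\|_\cA\lesssim J^{-1/32}(\log J)^{3/2}.
\end{equation}
By the Cauchy--Schwarz inequality the sum of $|z_1z_2|$ over
$|k_1+k_2|\le J^{1/4}$ is $O(J^{-1/2})$, and the sum of $|z_3|$ over
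$|k_3|\le J^{1/4}$ is $O(J^{-1/4})$. So we may fix the signs and
$k_1,k_2$ with $|k_1+k_2|>J^{1/4}$, and consider the set $\Sigma$ of
the $k_3$ with $J^{1/4}<|k_3|\le J_1$ that contribute to $Z_1$.

The quantity $|\tau|-\lambda_k$ is a Lipschitz function of
$k_3\in\R^2$. Hence its modulus is at most $2J^{1/8}$ on the unit
squares centered at the points of $\Sigma$. On a circle
$|k_3|=r\ge J^{1/4}/2$ the number $\tau$ is constant, so this condition
confines $|k_1+k_2+k_3|$ to an interval of length $O(J^{1/8})$. The
cosine of the angle between $k_1+k_2$ and $k_3$ is then confined to an
interval of length
$O\big(J^{1/8}(r^{-1}+|k_1+k_2|^{-1})\big)=O(J^{-1/8})$, and the angle
to a set of measure $O(J^{-1/16})$. Integrating in polar coordinates we
get $\sum_\Sigma|k_3|^{-2}\lesssim J^{-1/16}\log J$. Therefore
$\sum_\Sigma|z_3|\lesssim J^{-1/32}(\log J)^{1/2}$, which proves
\eqref{near}.

Dividing each term of $Z_2$ by $\lambda_k^2-\tau^2$ we obtain a real
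function $w$ with
\[
w_{tt}+\Lambda^2w=Z_2,\qquad
\|w\|_\cA+\|w_t\|_\cA\lesssim J^{-1/8}(\log J)^{3/2}.
\]

\smallskip
{\it Step 4: switching off.} Let $T$ be a large power of $J$ and put
\[
\chi(t)=1-\alpha\Big(\frac{t-t_*-1}{T}\Big),\qquad
\vartheta=\chi^3-\beta,\qquad u=\chi v-\vartheta w .
\]
The function $\vartheta$ is supported in $[t_*,t_*+1+T]$. There $v=z+y$
and $\chi=\psi\chi$. A direct computation gives
\[
F(u)=\vartheta Z_1+\vartheta\big((z+y)^3-z^3\big)-f+2\chi'z_t+\chi''z
-2\vartheta'w_t-\vartheta''w+\big(u^3-\chi^3v^3\big).
\]
The Fourier transforms of $\vartheta$ and $\psi\chi$ are
$O(\min\{T,|\tau|^{-1},\tau^{-2}\})$, so these two functions have
$\cA$ norm $O(\log J)$. Moreover $\vartheta'$ and $\vartheta''$ have
norm $O(1)$, while $\chi'$ and $\chi''$ have norm $O(1/T)$. Since
$\|z_t\|_\cA$ is bounded by a power of $J$, we obtain
$\|F(u)\|_\cA\lesssim J^{-1/32}(\log J)^C$. The $L^2$ bound follows
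from $m\|v\|_2^2\le2E$, and the bounds on the derivatives follow from
those on $v$ and $z$. \qed

\begin{proposition}\label{approx}
There is $c\in(0,1)$ with the following property. For arbitrarily large
$N$ there exist $u_0\in\cP_{1/q}$ of complexity $N$ and times $t_i$
such that
\[
\|F(u_0)\|_\cA\le N^{-c},\qquad
\av{u_0^2}\le E_1:=(1+\sqrt{2E/m})^2,
\]
and $|u_0(t+t_i,x)-U_i^\kappa(t,x)|\le N^{-c}$ for $|t|\le R$ and
$i=1,\dots,\ell$.
\end{proposition}

\proof Apply lemma \ref{off} to each $U_i^\kappa$. We get functions
$u^{(i)}$ which vanish for $|t|\ge T_0$, where $T_0$ is an integer
bounded by a power of $J$. Put $t_i=3iT_0$, $q=(3\ell+2)T_0$,
$g=\sum_iu^{(i)}(t-t_i,x)$ and
\[
u^\sharp(t,x)=\sum_{n\in\Z}(-1)^n\big(g(t-n\pi q,x)+g(n\pi q-t,-x)\big).
\]
This function is real, even in $(t,x)$, and changes sign when $t$
increases by $\pi q$. So its Fourier coefficients are real and its
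frequencies lie in $\Gamma_{1/q}$. The supports of the summands are
disjoint, hence $F(u^\sharp)$ is given by the same formula with $F(g)$
in place of $g$.

If $\phi$ is supported in $|t|\le q$, then
$q^{-1}\sum_l|\hat\phi(l/q)|\lesssim\int|\hat\phi|$. To see this write
$\phi(t)=\phi(t)\psi_0(t/q)$ with a fixed cutoff $\psi_0$ and express
$\hat\phi$ as a convolution. It follows that
$\|F(u^\sharp)\|_\cA\lesssim J^{-1/40}$. The period and each derivative
of $u^\sharp$ are bounded by powers of $J$. We can therefore take for
$u_0$ the truncation of $u^\sharp$ to $|\xi|\le N$, with $N$ a
sufficiently large power of $J$. \qed

\subsection{The resonant interactions}

Put $\mu:=m+\kappa+3\av{u_0^2}$, so that
$m\le\mu\le\bar\mu:=m+1+3E_1$. In what follows the constants $C$ depend
only on $m$ and $\bar\mu$. Define
\[
G(u):=u_{tt}-\Delta u+\mu u+u^3-3\av{u^2}u,\qquad
\kappa(u):=\mu-m-3\av{u^2}.
\]
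Then $G(u_0)=F(u_0)$ and $\kappa(u_0)=\kappa$. A function $u$ solves
\eqref{KG} if $G(u)=0$ and $\kappa(u)=0$. The number $\kappa(u)$ is the
reserve of mass which is still available. As long as it is nonnegative
we have $|u_\xi|\le\sqrt{\bar\mu}$ for all $\xi$.

We measure errors $f\in\cP_\omega$ by the subadditive quantity
\[
[f]:=\sum_{\tau>0,\ k\ne0}|f_\xi|^{1/3}+\sum_{\tau>0,\ k=0}|f_\xi|^{1/6}.
\]
If $[f]\le1$ then $\|f\|_\cA\le2[f]$. Let $Q(\xi)=|k|^2-\tau^2$, and
let $Q(\xi,\xi')$ be the associated bilinear form.

Let $\zeta_1,\dots,\zeta_M\in\Gamma_\omega$ be distinct. We will use
frequencies $P,A_i,B_i\in\Gamma_\omega$ related by
\[
A_i+B_i-P=\zeta_i .
\]
A {\it formal frequency} is an expression
$X=\eta+\sigma P+\sum_i\gamma_iA_i$, in which $\eta\in\R\times\Z^2$,
the coefficients $\sigma,\gamma_i$ are integers, and $P,A_i$ are
regarded as independent symbols. Here $B_i$ stands for
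$\zeta_i+P-A_i$. We call $X$ {\it low} if $X=\eta$. We call it
{\it resonant} if it is low or is an integer multiple of one of the
$P,A_i,B_i$.

\begin{lemma}\label{algebra}
Let $u\in\cP_\omega$ and
$v=ae_P+\sum_i(b_ie_{A_i}+b_i'e_{B_i})$. Assume that
$\pm P,\pm A_i,\pm B_i$ are distinct and do not occur in $u$. Then
\begin{align*}
G(u+v)={}&G(u)+6a\sum_ib_ib_i'e_{\zeta_i}
+\Big((Q(P)+\mu-3a^2)a+6\sum_iu_{\zeta_i}b_ib_i'\Big)e_P\\
&+\sum_i\Big((Q(A_i)+\mu-3b_i^2)b_i+6u_{\zeta_i}ab_i'\Big)e_{A_i}\\
&+\sum_i\Big((Q(B_i)+\mu-3b_i'^2)b_i'+6u_{\zeta_i}ab_i\Big)e_{B_i}\\
&+a^3e_{3P}+\sum_i\big(b_i^3e_{3A_i}+b_i'^3e_{3B_i}\big)+{\cal R},
\end{align*}
where ${\cal R}$ is the sum of the terms of $(u+v)^3$ with nonresonant
formal frequency.
\end{lemma}

\proof Expand $(u+v)^3$ in exponentials. The terms in which two factors
have opposite frequencies and the total frequency is not low, together
with the terms $u\,v\,v$ in which the two factors from $v$ have
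opposite frequencies, combine with $-3\av{(u+v)^2}(u+v)$. What remains
is $-3\av{u^2}u$, which belongs to $G(u)$, and the terms
$-3a^3,-3b_i^3,-3b_i'^3$. Even multiples of $P,A_i,B_i$ do not occur,
since they are not in $\Gamma_\omega$. Comparing the coefficients of
the symbols, one sees that the only other resonant sums involving $v$
are, up to sign, the third harmonics and
\[
A_i+B_i-P=\zeta_i,\quad A_i+B_i-\zeta_i=P,\quad
P-B_i+\zeta_i=A_i,\quad P-A_i+\zeta_i=B_i .
\]
Each of these four sums occurs in $6$ orders. \qed

All the coefficients in this formula are real, because we work with
even functions. Thus the coefficients of $e_P,e_{A_i},e_{B_i}$ can be
made small by prescribing the values of $Q$.

\subsection{The first correction}

\begin{lemma}\label{freq}
Let $N$ be a large integer and $q\le N$. Let
$\zeta_1,\dots,\zeta_M\in\Gamma_{1/q}$ be distinct up to sign, with
$|\zeta_i|\le N$, and let $s_0,\dots,s_M\in[-N,N]$. After changing the
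sign of some of the $\zeta_i$, one can find an odd $n\le N^C$ and
$P,A_i\in\Gamma_{1/(nq)}$ of size at most $N^C$ such that
\begin{itemize}
\item[(i)] $|Q(P)-s_0|$, $|Q(A_i)-s_i|$ and $|Q(B_i)-s_i|$ are at most
$1/N$;
\item[(ii)] $|Q(X)|\ge N$ for every nonresonant
$X=\eta+\sigma P+\sum\gamma_iA_i$ with $\eta\in q^{-1}\Z\times\Z^2$,
$|\eta|\le3N$, $|\sigma|\le3$ and $\sum|\gamma_i|\le3$.
\end{itemize}
\end{lemma}

\proof We will use a large parameter $K$. In this proof the constants
implied by $O(\cdot)$ may be as large as $N^C$, and neither they nor
the exponents $C$ depend on $K$ until $K$ is fixed.

Let $\bd=(1,7N)$, $\bd^\perp=(-7N,1)$ and $\rho=|\bd|$. Introduce the
coordinates
\[
\nu(\xi)=\tfrac12(\tau+k\cdot\bd/\rho),\qquad
Y(\xi)=k\cdot\bd^\perp/\rho,\qquad h(\xi)=\tau-k\cdot\bd/\rho ,
\]
in which $Q=Y^2-2\nu h$. If $\eta=(l/q,k)\ne0$ and $|\eta|\le6N$, then
$l^2\rho^2-q^2(k\cdot\bd)^2$ is a nonzero integer. Indeed $\rho$ is
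irrational, and $k\cdot\bd\ne0$ when $k\ne0$. Hence
$|h(\eta)|\ge N^{-C}$. We choose the signs so that
$h_i:=h(\zeta_i)>0$.

\smallskip
{\it Step 1: the limit configuration.} Given angles $\varphi_i$, put
\[
\theta_i=\tfrac12(1+\sin\varphi_i),\qquad
Y_i=(h_i/2)^{1/2}\cos\varphi_i,\qquad\text{so that}\quad
Y_i^2=2h_i\theta_i(1-\theta_i).
\]
We will arrange that the rescaled coordinates $(\nu/K,Y/\sqrt K,h)$ of
$\eta$, $P$ and $A_i$ are, up to $O(K^{-1/4})$,
\begin{equation}\label{limit}
(0,0,h(\eta)),\qquad(1,0,0),\qquad(\theta_i,Y_i,h_i(1-\theta_i)).
\end{equation}
Then $Q(X)=K\big(Q_X+O(K^{-1/4})\big)$, where
\[
Q_X=\Big(\sum\gamma_iY_i\Big)^2
-2\Big(\sigma+\sum\gamma_i\theta_i\Big)
\Big(h(\eta)+\sum\gamma_ih_i(1-\theta_i)\Big).
\]
This is a trigonometric polynomial of degree at most $2$ in at most
three of the angles. We claim that $\sup|Q_X|\ge N^{-C}$ for $X$ as in
(ii).

If $\gamma_i\gamma_j\ne0$ for some $i\ne j$, the coefficient of
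$\cos\varphi_i\cos\varphi_j$ is $\gamma_i\gamma_j\sqrt{h_ih_j}$. If all
the $\gamma_i$ vanish, then $Q_X=-2\sigma h(\eta)$, which is zero only
if $X$ is low or a multiple of $P$. If only $\gamma_i$ is nonzero, then
\[
Q_X=-2(1-\theta_i)\,\sigma\,h(\eta+\gamma_i\zeta_i)
-2\theta_i\,(\sigma+\gamma_i)\,h(\eta).
\]
This vanishes identically only if $X=\gamma_iA_i$ or $X=-\gamma_iB_i$.
In each case the claim follows from the lower bound on $|h|$.

For a trigonometric polynomial $p$ of degree at most $2$ in three
variables, the set $\{|p|\le s\sup|p|\}$ has measure at most $Cs^{c_0}$,
with absolute constants $C,c_0>0$. This standard fact follows by
factorization in one variable and then by Fubini's theorem. Fix
$\delta=N^{-C}$ with $20\rho h_i\delta\le1/N$ for all $i$, and choose
the $\varphi_i$ independently and uniformly in $[\delta,2\delta]$.
There are at most $N^C$ formal frequencies in (ii). So with positive
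probability $|Q_X|\ge N^{-C}$ for all of them, with a larger $C$. We
fix such angles.

\smallskip
{\it Step 2: the frequencies.} Take $K\in\rho\Z$, and let $P$ have
spatial part $K\bd/\rho$ and time part $(K^2-s_0)^{1/2}$. Fix $i$ and
an integer $y$ with $\rho y=Y_i\sqrt K+O(1)$. For real $p$ with
$|\rho p-\theta_iK|\le K^{3/4}$, let $A(p)$ have spatial part
$p\bd+y\bd^\perp$ and the positive time part $\tau_A$ for which
$Q(A(p))=s_i$. Since $h=(Y^2-Q)/2\nu$, the frequencies $P$ and $A(p)$
satisfy \eqref{limit}.

Put $Z=P+\zeta_i$ and $\phi(p)=Q(Z-A(p))$. At the center
$\rho p=\theta_iK$ the coordinates $(\nu,Y,h)$ of $Z-A(p)$ are
\[
(1-\theta_i)K+O(1),\qquad-Y_i\sqrt K+O(1),\qquad
h_i\theta_i+O(K^{-1/2}).
\]
Hence $\phi=O(\sqrt K)$ there. On the whole interval, differentiating
$\phi=Q(Z)+s_i-2Q(Z,A(p))$, we find
\[
\phi'(p)=2\rho\Big(h(Z)-h(A(p))\frac{\tau_Z}{\tau_A}\Big)
=2\rho h_i\frac{2\theta_i-1}{\theta_i}+O(K^{-1/4}).
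\]
For large $K$ this lies between $\rho h_i\delta/2$ and
$10\rho h_i\delta\le1/(2N)$. The interval has length $2K^{3/4}/\rho$,
so $\phi$ crosses the value $s_i$, and there is an integer $p$ with
$|\phi(p)-s_i|\le1/(2N)$. We put $A_i=A(p)$.

Finally take an odd $n$ of the order of $K^2$ and round the time parts
of $P$ and of the $A_i$ to odd multiples of $1/(nq)$. This changes the
values of $Q$ under consideration by $O(1/K)$. Both (i) and (ii) hold
if $K$ is of the order of a sufficiently large power of $N$. \qed

\begin{lemma}\label{round}
Let $N$ be large and let $u$ and $f=\sum_{i=1}^Mc_ie_{\zeta_i}$ be
elements of $\cP_{1/q}$ of complexity $N$. Assume that
$\kappa(u)\ge0$, $1/N\le a\le1$ and $\sum|c_i|\le a^3$. Then there are
$u',f',r\in\cP_{1/(nq)}$, with $n$ odd, all of complexity $N^C$, such
that
\[
G(u')=G(u)-f+f'+a^3e_{3P}+r,\qquad[r]\le1/N,\qquad
\|u'-u\|_\infty\le Ca\sqrt{\log N}.
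\]
Here $f'$ has at most $2M$ terms, and the sum of the moduli of its
coefficients is at most $(\sum|c_i|/a)^{3/2}$.
\end{lemma}

\proof Let $\sigma_i={\rm sign}\,c_i$,
$b_i=\pm(|c_i|/6a)^{1/2}$ and $b_i'=-\sigma_ib_i$, so that
$6ab_ib_i'=-c_i$. In lemma \ref{algebra} the coefficients of $e_P$,
$e_{A_i}$ and $e_{B_i}$ vanish if $Q(P)=s_0$ and $Q(A_i)=Q(B_i)=s_i$,
where
\[
s_0=-\mu+3a^2+a^{-2}\sum u_{\zeta_i}c_i,\qquad
s_i=-\mu+3b_i^2+6\sigma_iau_{\zeta_i}.
\]
These numbers are bounded and do not depend on the signs of the $b_i$.
Apply lemma \ref{freq} with $N^D$ in place of $N$, where $D$ is a large
integer. By (ii) no nonresonant sum of two frequencies vanishes, so
lemma \ref{algebra} applies.

Put $f'=\sum(b_i^3e_{3A_i}+b_i'^3e_{3B_i})$, which has the stated
properties. Define $z$ by dividing each term of $-{\cal R}$ by
$Q(X)+\mu$, where $X$ is its frequency, and put $u'=u+v+z$. The linear
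part of $G$ applied to $z$ cancels ${\cal R}$. The remainder $r$
consists of the terms in $e_P,e_{A_i},e_{B_i}$ and of the cubic terms
containing $z$. It has at most $N^{C_0}$ terms, each of size at most
$N^{C_0-D}$, where $C_0$ does not depend on $D$. We fix $D$ so that
$[r]\le1/N$ and $\|z\|_\cA\le1/N$.

It remains to choose the signs of the $b_i$. Take them independent and
uniformly distributed. Since $\sum b_i^2\le a^2$, Hoeffding's inequality
shows that at a given point $|v-ae_P|>sa$ with probability at most
$2e^{-s^2/32}$. The period and the gradient of $v$ are at most $N^C$,
so a grid of $N^C$ points determines $\|v\|_\infty$ up to $1/N$. Taking
$s=C\sqrt{\log N}$ we find signs with
$\|v\|_\infty\le Ca\sqrt{\log N}$. \qed

\begin{proposition}\label{first}
Let $\epsilon>0$. If $N$ in proposition \ref{approx} is large enough,
there exist $\omega>0$ and $u_*\in\cP_\omega$ with
$\|u_*-u_0\|_\infty\le\epsilon$ and $[G(u_*)]\le\epsilon$.
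\end{proposition}

\proof Put $a=N^{-c/4}$ and $f_0=G(u_0)$, and apply lemma \ref{round}
repeatedly, with $f_{j+1}=f_j'$. After $j$ rounds the complexity is at
most $(3N)^{C^j}$. The function $f_j$ has $O(2^jN^4)$ terms and, by
induction, the sum of the moduli of its coefficients is at most
$a^{3+(3/2)^j}$. Thus $[f_j]\le C2^jN^4a^{(3/2)^j/6}$. Fix $j$,
depending only on $c$, such that this tends to $0$ as $N\to\infty$.

Each of the $j$ rounds changes $u$ by $O(a\sqrt{\log N})$ in the sup
norm, so the reserve remains positive for large $N$. Each round leaves
an error $a^3e_{3P}+r$ with $[a^3e_{3P}+r]\le a^{1/2}+1/N$. All these
quantities tend to $0$. \qed

\subsection{The second correction}

The previous construction multiplies the period by a large integer, so
it can be used only finitely many times. From now on we change $\omega$
only slightly. We label the elements of $\Gamma_\omega$ by
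$(l,k)\in\Z\times\Z^2$ and thereby identify all the spaces
$\cP_\omega$. This preserves $\|\cdot\|_\cA$, $[\,\cdot\,]$ and
$\kappa(\cdot)$. We write $G_\omega$, and
$Q_\omega(l,k)=|k|^2-\omega^2l^2$, to show the dependence on $\omega$.

\begin{lemma}\label{step}
Let $u\in\cP_\omega$ with $\kappa(u)\ge0$. Let $\zeta\in\Gamma_\omega$,
$0<|a|\le1$, $b=a^3/(8\mu)$ and $\epsilon>0$. There exist $\omega'$ with
$|\omega'-\omega|<\epsilon$ and $u'=u+v+z\in\cP_{\omega'}$ such that
$\|z\|_\cA<\epsilon$, the function
\[
v=\sum_{X\in\{P,A,B\}}(ae_X+be_{3X})
\]
has six distinct frequencies which do not occur in $u$, and
\[
G_{\omega'}(u')=G_\omega(u)+6a^3e_\zeta+r,\qquad
[r]\le C\,[6a^3e_\zeta]^{4/3}.
\]
The same holds with $v=ae_A+be_{3A}$,
$G_{\omega'}(u')=G_\omega(u)+r$ and $[r]\le C|a|^{4/3}$.
\end{lemma}

\proof Since $[G_{\omega'}(u)-G_\omega(u)]\to0$ as
$\omega'\to\omega$, we may assume that $\omega$ is transcendental.
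Write $\zeta=(l_0,j)$. Only finitely many low frequencies will enter
the argument. Choose $\bd\in\Z^2$ so that neither $\bd$ nor its
rotation $\bd^\perp$ by a right angle is orthogonal to any of their
nonzero spatial parts. Put $\rho=|\bd|$ and
$h(l,k)=\omega l-k\cdot\bd/\rho$. Then $h$ does not vanish at any of
the nonzero low frequencies that enter. In this proof $O(1)$ and $o(1)$
refer to a limit $y\to\infty$ with all the data fixed.

\smallskip
{\it Step 1: the frequencies.} Let $s=-\mu+3a^2-6u_\zeta a$. For
integers $y,p,L$, with $L$ odd, put
\[
\Xi=(L,p\bd),\qquad A=\Xi+(0,y\bd^\perp),\qquad
B=\Xi-(0,y\bd^\perp),\qquad P=2\Xi-\zeta .
\]
Define $\omega'>0$ by $\omega'^2L^2=\rho^2(p^2+y^2)-s$, and write
$Q=Q_{\omega'}$. Then $Q(A)=Q(B)=s$ and $Q(\Xi)=s-\rho^2y^2$. Moreover
\[
Q(P)=4\big(g(L,p)-\rho^2y^2\big)+4s+4l_0\frac{\rho^2y^2-s}{L}+Q(\zeta),
\qquad g(L,p):=\frac{l_0\rho^2p^2}{L}-p\,\bd\cdot j .
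\]
The function $g$ is homogeneous of degree one. On the line
$\rho p=\omega L$ it equals $\omega Lh(\zeta)$, and its gradient is the
constant vector
\[
\mathbf g=(-l_0\omega^2,\ 2l_0\rho\omega-\bd\cdot j).
\]
Let $(L_y,p_y)$ be the real point of this line at which $g=\rho^2y^2$.
If $(L,p)-(L_y,p_y)$ stays bounded, then $|L|$ and $|p|$ are of order
$y^2$, $\omega'=\omega+O(y^{-2})$, and
\[
Q(P)=4\,\mathbf g\cdot(L-L_y,\,p-p_y)+{\rm const}+o(1).
\]
The ratio of the components of $\mathbf g$ is irrational, because
$\omega$ is transcendental and $l_0\ne0$. So
$\mathbf g\cdot(2\Z\times\Z)$ is dense in $\R$. Hence, for each large
$y$, we can choose $(L,p)$ within bounded distance of $(L_y,p_y)$, with
$L$ odd, so that $|Q(P)-s|\le|a|^3$.

\smallskip
{\it Step 2: the divisors.} Write a formal frequency as
$X=\eta+n_1A+n_2B$, with $\eta=(l,k)$. Those occurring in $G(u+v)$ have
$|n_1|,|n_2|\le9$. Let $n=n_1+n_2$ and $n'=n_1-n_2$. Using
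$Q(\Xi,\eta)=-\omega Lh(\eta)+O(1)$ and
$\rho^2y^2=\omega Lh(\zeta)+O(1)$ we get
\[
Q(X)=-2\omega L\,h(2n_1n_2\zeta+n\eta)+2n'y\,\bd^\perp\cdot k+O(1).
\]
Therefore $|Q(X)|\to\infty$ unless
\begin{equation}\label{exc}
2n_1n_2\zeta+n\eta=0\qquad\text{and}\qquad n'k=0 .
\end{equation}
Call $X$ {\it exceptional} if \eqref{exc} holds. Resonant frequencies
are exceptional. If $X$ is exceptional and not low, then $n\ne0$. So
$\eta$ is determined by $(n_1,n_2)$, there are at most $19^2$ such $X$,
and their spatial parts are nonzero for large $y$. If $j\ne0$, then
\eqref{exc} forces $n_1n_2=0$ or $n_1=n_2$, and $X$ is resonant.

The nonexceptional terms of $G_{\omega'}(u+v)$ have bounded number and
size. We remove them by a corrector $z$, defined as in lemma
\ref{round}. Then $\|z\|_\cA=o(1)$, and the new error $r_0$ produced by
$z$ has $[r_0]=o(1)$.

\smallskip
{\it Step 3: the exceptional terms.} A frequency $\eta+dX$ with
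$X\in\{P,A,B\}$, $d\ne0$ and $\eta\ne0$ is never exceptional. So
$3(u^2-\av{u^2})v$ contains no exceptional term. In $uv^2$, once the
two factors from $v$ are chosen and are not opposite, at most one
frequency of $u$ gives an exceptional term, and its coefficient is
bounded by $\sqrt{\bar\mu}$. Apart from the low ones, there are thus at
most $C$ exceptional terms which are at least quadratic in $v$. Each is
at most $Ca^2$, and at most $Ca^4$ if it contains a factor $b$.

The resonant terms without a factor $b$ are given by lemma
\ref{algebra}. By the choice of $s$, the coefficients of $e_A$ and
$e_B$ there vanish, and that of $e_P$ is at most $a^4$. The term
$a^3e_{3X}$ combines with the linear term $(9Q(X)+\mu)be_{3X}$. Their
sum is at most $Ca^4$, since $|Q(X)+\mu|\le C|a|$. A sum of three
frequencies of $v$ is low only if it equals $d(A+B-P)$ with
$d=\pm1,\pm3$. Hence the low part of $G_{\omega'}(u+v)$ is exactly
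$G_{\omega'}(u)+6a^3e_\zeta+6b^3e_{3\zeta}$.

If $j\ne0$ there are no other exceptional terms, so for large $y$
\[
[r]\le C(|a|^{4/3}+|a|^3),\qquad\text{while}\qquad[6a^3e_\zeta]\ge|a|.
\]
If $j=0$ there may be terms of order $a^2$, with nonzero spatial
frequency. Then
\[
[r]\le C(|a|^{2/3}+|a|^{3/2}),\qquad\text{while}\qquad
[6a^3e_\zeta]\ge|a|^{1/2}.
\]
This proves the first statement. For the second one take any $\zeta$
with $j\ne0$ and $s=-\mu+3a^2$, and omit the waves $P$ and $B$. \qed

\begin{proposition}\label{second}
There is $\kappa_0>0$, depending only on $m$ and $\bar\mu$, with the
following property. Let $u\in\cP_\omega$ satisfy
\begin{equation}\label{hyp}
0<\kappa(u)\le\kappa_0,\qquad[G_\omega(u)]\le\tfrac1{10}\kappa(u)^{1/2}.
\end{equation}
Then there are $\omega'$, arbitrarily close to $\omega$, and a solution
$\tilde u$ of \eqref{KG} with frequencies in $\Gamma_{\omega'}$, such
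that $\|\tilde u-u\|_\cA\le C\kappa(u)^{1/2}$.
\end{proposition}

\proof Put $\varkappa=\kappa(u)$ and write
$G_\omega(u)=\sum c_ie_{\zeta_i}$, $w_i=[c_ie_{\zeta_i}]$. Apply lemma
\ref{step} once for each $i$, with $\zeta=\zeta_i$, $6a_i^3=-c_i$ and
$\epsilon$ very small. Note that $|a_i|\le w_i$. If $\kappa_0$ is small,
the $i$-th step lowers the reserve by at most $20a_i^2$. The total loss
is at most $20(\sum w_i)^2\le\varkappa/5$, so the reserve stays
positive and the lemma is applicable at each step.

Next apply the second part of the lemma, choosing
$a\le C\varkappa^{1/2}$ so that the reserve drops to a value in
$[\varkappa/5,\varkappa/3]$. The resulting $u'\in\cP_{\omega'}$
satisfies $\|u'-u\|_\cA\le C\varkappa^{1/2}$ and
\[
[G_{\omega'}(u')]\le C\sum w_i^{4/3}+Ca^{4/3}\le C\varkappa^{2/3}
\le\tfrac1{10}(\varkappa/5)^{1/2},
\]
provided $\kappa_0$ is small. So \eqref{hyp} holds again and we can
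iterate. The reserves tend to zero geometrically. Hence the iterates
converge in $\|\cdot\|_\cA$ to some $\tilde u$, and their errors tend
to zero. The changes of $\omega$ can be taken with arbitrarily small
sum. In the limit $G_{\omega'}(\tilde u)=0$ in the sense of
distributions and $\kappa(\tilde u)=0$, so $\tilde u$ solves
\eqref{KG}. \qed

\subsection{Conclusion}

The constants $\kappa_0$ and $C$ of proposition \ref{second} do not
depend on $\kappa$ or $N$. Fix $\kappa\le\kappa_0/2$ so small that
$C\sqrt{2\kappa}<\varepsilon/4$ and $|U_i^\kappa-U_i|<\varepsilon/4$
for $|t|\le R$.

Take $N$ large and apply propositions \ref{approx} and \ref{first}. We
obtain $u_*\in\cP_\omega$ with
$|u_*(t+t_i,x)-U_i^\kappa(t,x)|<\varepsilon/4$ for $|t|\le R$. Since
$\av{u_*^2}-\av{u_0^2}$ is as small as we like, we can also arrange
that $\kappa(u_*)\in[\kappa/2,2\kappa]$ and that $u_*$ satisfies
\eqref{hyp}.

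Proposition \ref{second} now gives a solution $u$ of \eqref{KG}, of
period $2\pi/\omega'$ and with absolutely convergent Fourier series,
such that $|u(t,x)-u_*(\omega't/\omega,x)|<\varepsilon/4$ everywhere.
If $\omega'$ is close enough to $\omega$, then
$|u_*(\omega't/\omega,x)-u_*(t,x)|<\varepsilon/4$ on the bounded
intervals $|t-t_i|\le R$. Adding the four estimates we get
\eqref{close}, and theorem \ref{main} is proved.

\section{Applications}

\subsection{The Cauchy data of the periodic solutions}

\begin{corollary}
The Cauchy data of the continuous periodic solutions of \eqref{KG} are
dense in $L^2(\T^2)\times H^{-1}(\T^2)$.
\end{corollary}

\proof For a free wave $z$, Parseval's identity shows that the norm of
its Cauchy data in $L^2\times H^{-1}$ is equivalent to
$\|z\|_{L^2([-1,1]\times\T^2)}$. By proposition \ref{wp}, convergence in
$\cS$ therefore implies convergence of the Cauchy data in this space.
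Since smooth data are dense, corollary \ref{poincare} gives the
result. \qed

\subsection{The flow on the space of continuous solutions}

\begin{corollary}
Any finite number of nonempty open subsets of $\cS$ are met by a single
periodic orbit. In particular the flow $\Phi^s$ is transitive and has
dense periodic orbits, that is, it is chaotic in the sense of Devaney.
Every continuous first integral on $\cS$ is constant.
\end{corollary}

\proof The first statement is a reformulation of theorem \ref{main}. A
continuous first integral is constant on each orbit, so its values at
any two points are arbitrarily close to each other. \qed

\section{Appendix: Proof of proposition \ref{wp}}

Here $\Lambda=(m-\Delta)^{1/2}$. Let
\[
Dg(t)=\int_0^t\Lambda^{-1}\sin((t-s)\Lambda)\,g(s)\,ds .
\]
On bounded time intervals $D$ maps $L^1_tL^2_x$ continuously into
$C_tH^1_x\cap C^1_tL^2_x$. For $t>0$ the kernel of
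$\Lambda^{-1}\sin(t\Lambda)$ is a constant multiple of the
periodization of
\[
(t^2-|x|^2)^{-1/2}\cos\big(\sqrt{m(t^2-|x|^2)}\big)\,
{\bf 1}_{|x|<t}.
\]
This is bounded in $L^{3/2}(\T^2)$ for bounded $t$. Hence $D$ also maps
$L^1_tL^3_x$ continuously into the space of continuous functions.

Given $z\in\cS_0$, we look for $u=z+w$ with $w=-D(z+w)^3$. Since
$H^1\subset L^9$, the contraction principle gives a unique local
solution $w\in C_tH^1_x$. To continue it we use the energy argument of
[BT14]. The function
${\cal E}=\frac12\|w_t\|_2^2+\frac12\|\Lambda w\|_2^2+\frac14\int w^4$
satisfies
\[
|\dot{\cal E}|=\Big|\int w_t(z^3+3z^2w+3zw^2)\Big|\le C(1+{\cal E}),
\]
where $C$ depends only on $\sup|z|$ over the time interval considered.
So $w$ is global. By Gronwall's lemma it depends continuously on $z$ in
$C_tH^1_x$. Then $(z+w)^3$ depends continuously on $z$ in $C_tL^3_x$.
Therefore $u\in\cS$ and the map $z\mapsto u$ is continuous.

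Conversely, if $u\in\cS$ then $z=u+D(u^3)$ belongs to $\cS_0$, has the
same Cauchy data as $u$, and depends continuously on $u$. Moreover
$u-z\in C_tH^1_x$, so $u$ is the solution constructed above from $z$.
This proves uniqueness and shows that $z\mapsto u$ is a homeomorphism.

Finally, convolution in $x$ approximates any $z\in\cS_0$ by smooth free
waves. The corresponding solutions of \eqref{KG} have smooth Cauchy
data, so they are smooth by the Sobolev estimates recalled after
\eqref{cube}. This completes the proof.

\section*{References}

\footnotesize
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[AI16] Asaoka, M., Irie, K.: {\sl A $C^\infty$ closing lemma for
Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal.
{\bf 26} (2016), 1245--1254.

[BB05] Bambusi, D., Berti, M.: {\sl A Birkhoff--Lewis-type theorem for
some Hamiltonian PDEs}, SIAM J. Math. Anal. {\bf 37} (2005), 83--102.

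[BBV04] Berti, M., Biasco, L., Valdinoci, E.: {\sl Periodic orbits close
to elliptic tori and applications to the three-body problem}, Ann. Sc.
Norm. Super. Pisa (5) {\bf 3} (2004), 87--138.

[BeBo10] Berti, M., Bolle, P.: {\sl Sobolev periodic solutions of
nonlinear wave equations in higher spatial dimensions}, Arch. Ration.
Mech. Anal. {\bf 195} (2010), 609--642.

[BD10] Biasco, L., Di Gregorio, L.: {\sl A Birkhoff--Lewis type theorem
for the nonlinear wave equation}, Arch. Ration. Mech. Anal. {\bf 196}
(2010), 303--362.

[BL34] Birkhoff, G.D., Lewis, D.C.: {\sl On the periodic motions near a
given periodic motion of a dynamical system}, Ann. Mat. Pura Appl.
{\bf 12} (1934), 117--133.

[Bou95] Bourgain, J.: {\sl Construction of periodic solutions of
nonlinear wave equations in higher dimension}, Geom. Funct. Anal.
{\bf 5} (1995), 629--639.

[BT14] Burq, N., Tzvetkov, N.: {\sl Probabilistic well-posedness for the
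cubic wave equation}, J. Eur. Math. Soc. {\bf 16} (2014), 1--30.

[Chr05] Christ, M.: {\sl Nonuniqueness of weak solutions of the
nonlinear Schr\"odinger equation}, arXiv:math/0503366.

[CZ83] Conley, C., Zehnder, E.: {\sl An index theory for periodic
solutions of a Hamiltonian system}, Lecture Notes in Math. 1007,
Springer, 1983, 132--145.

[CW93] Craig, W., Wayne, C.E.: {\sl Newton's method and periodic
solutions of nonlinear wave equations}, Comm. Pure Appl. Math. {\bf 46}
(1993), 1409--1498.

[DS13] De Lellis, C., Sz\'ekelyhidi, L.: {\sl Dissipative continuous
Euler flows}, Invent. Math. {\bf 193} (2013), 377--407.

[FM26] Ficek, F., Maliborski, M.: {\sl New time-periodic solutions to
the cubic conformal wave equation on ${\bf S}^3$: I Spherical
symmetry}, arXiv:2610.32600.

[GMPR26] Gismondi, N., Ma, K., Pathak, M., Radu, A.F.: {\sl Non-unique
solutions to the periodic gKdV equation}, arXiv:2606.06916.

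[Iri15] Irie, K.: {\sl Dense existence of periodic Reeb orbits and ECH
spectral invariants}, J. Mod. Dyn. {\bf 9} (2015), 357--363.

[Nas54] Nash, J.: {\sl $C^1$ isometric imbeddings}, Ann. of Math.
{\bf 60} (1954), 383--396.

[Pen26] Peng, Q.: {\sl Sharp nonuniqueness for singular solutions of the
one-dimensional periodic cubic NLS}, arXiv:2608.07866.

[Poi92] Poincar\'e, H.: {\it Les m\'ethodes nouvelles de la m\'ecanique
c\'eleste}, Tome I, Gauthier-Villars, Paris, 1892.

[PZ03] Priola, E., Zabczyk, J.: {\sl Null controllability with vanishing
energy}, SIAM J. Control Optim. {\bf 42} (2003), 1013--1032.

[PR83] Pugh, C., Robinson, C.: {\sl The $C^1$ closing lemma, including
Hamiltonians}, Ergodic Theory Dynam. Systems {\bf 3} (1983), 261--313.

[Rab78] Rabinowitz, P.H.: {\sl Free vibrations for a semilinear wave
equation}, Comm. Pure Appl. Math. {\bf 31} (1978), 31--68.

[SZ54] Salem, R., Zygmund, A.: {\sl Some properties of trigonometric
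series whose terms have random signs}, Acta Math. {\bf 91} (1954),
245--301.

[Shn97] Shnirelman, A.: {\sl On the nonuniqueness of weak solution of
the Euler equation}, Comm. Pure Appl. Math. {\bf 50} (1997),
1261--1286.

\end{document}
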